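\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\Sol}{\mathcal S}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1.}\ }
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\title[Kruzhkov's estimate for gas dynamics]{Kruzhkov's estimate for gas dynamics: $L^1$ Lipschitz stability of large $BV$ solutions among bounded entropy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the estimate $\|U(t)-\bar U(t)\|_{L^1}\le L\|U(0)-\bar U(0)\|_{L^1}$ for isentropic gas dynamics when only one of the two solutions has bounded variation. The other solution $U$ is any bounded entropy solution away from vacuum. No smallness, variation bound or trace property is assumed of it. The estimate holds with $L$ independent of time for small $BV$ perturbations of Riemann solutions of any size. It holds for a short time for arbitrary $BV$ data that open no vacuum, and up to any finite time for piecewise smooth solutions with large interacting shocks. Earlier weak--$BV$ estimates were of H\"older type and assumed strong traces. The proof is an $L^1$ version of the theory of a-contraction with shifts.
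\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the system of isentropic gas dynamics in Lagrangian coordinates,
\begin{equation}\label{system}
\partial_tU+\partial_xf(U)=0,\qquad U=(v,u),\qquad f(U)=(-u,p(v)).
\end{equation}
The state space is $\mathcal V=(0,\infty)\times\R$. The \emph{pressure} $p$ is smooth, with $p'<0$ and $p''>0$. The main example is $p=v^{-\gamma}$, $\gamma\ge1$.

An \emph{entropy} $E$ and its \emph{flux} $Q$ are related by $\nabla Q=\nabla E\,\nabla f$. The energy $\eta=u^2/2-\int^vp$ is a strictly convex entropy, with flux $q=pu$. We write
\[
E(U|b)=E(U)-E(b)-\nabla E(b)\cdot(U-b),
\]
and define $p(v|v')$ in the same way.

A \emph{box} is a compact rectangle $\K=[v_0,v_1]\times[u_0,u_1]\subset\mathcal V$. The class $\Sol_\K(T)$ of \emph{entropy solutions} consists of all $U\in C([0,T];L^1_{\rm loc}(\R))$ with values in $\K$ such that
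\begin{equation}\label{entropy}
\partial_tE(U)+\partial_xQ(U)\le0\quad\text{in }\mathcal D'(\R\times(0,T))
\end{equation}
for every smooth entropy $E$ that is convex on $\K$. Taking $E=\pm v,\pm u$ gives \eqref{system}. The class grows with $\K$, and continuity at positive times is in fact automatic \cite{Tal1}. We write $U^0=U(\cdot,0)$.

For a scalar conservation law, Kruzhkov \cite{Kru} proved that
\begin{equation}\label{kruzhkov}
\int_{x_1}^{x_2}|U(x,T)-\bar U(x,T)|\,dx\le L\int_{x_1-rT}^{x_2+rT}|U^0(x)-\bar U^0(x)|\,dx,
\end{equation}
with $L=1$, for any two bounded entropy solutions. For systems there are two theories, and each recovers a part of this statement.

The $L^1$ theory \cite{BC1,BCP,BLY} gives \eqref{kruzhkov} when \emph{both} solutions have small variation. It extends to the case where both are small $BV$ perturbations of one large Riemann solution \cite{BC2,Lew}. Its functionals are built from the waves of the two solutions, and have no meaning when one solution is only bounded.

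The $L^2$ theory allows one rough solution. It starts from the relative entropy method of Dafermos and DiPerna (see \cite{Daf}), and treats a shock by weighting its two sides differently and giving it an artificial velocity. This is the method of a-contraction with shifts \cite{LV,KV}. Krupa \cite{Kr} applied it to piecewise smooth solutions with one large shock, and showed that the shift can be made to dissipate the square of its own velocity error. He also raised the question of uniqueness for $BV$ solutions within a larger class, in particular for the $2\times2$ Euler system with large data.

Chen, Krupa and Vasseur \cite{CKV} then proved that small $BV$ solutions of $2\times2$ systems are unique and stable among bounded solutions with the Strong Trace Property. Cheng \cite{Che} allowed large data for the isothermal gas. The best quantitative result we know of is due to Chen, Faile and Krupa \cite{CFK} (see also \cite{ChFK,KMOV}). It bounds the left side of \eqref{kruzhkov} by the $L^2$ norm of $U^0-\bar U^0$, with a constant that grows with $T$ and $x_2-x_1$. In $L^1$ this is H\"older continuity with exponent $1/2$. The Strong Trace Property is a hypothesis in these results; see \cite{Kr2} for its role when a single entropy is imposed. Talamini \cite{Tal2} has proved that entropy solutions have traces, but in a sense weaker than the one used to construct shifts.

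Our aim is to obtain the conclusion of the $L^1$ theory for a rough solution, with no trace hypothesis. There are three ingredients.

\emph{An entropy with a corner.} We add to $\eta(U|b)$ a small multiple of two entropies that behave like the absolute values of the increments of the Riemann invariants. The sum is a convex entropy comparable to $|U-b|$. We prove an a-contraction inequality for it, for shocks of all strengths. The dissipation is now the \emph{first} power of the velocity error. Entropies cut along a characteristic line are classical \cite{Ser,PT}; the new point is this inequality.

\emph{A shift obtained by minimization.} Instead of solving a differential inclusion, we minimize the weighted entropy over the position of the shock. We show that generic minimizers are points at which the structure theorems of \cite{AMT,Tal2} apply. (For a minimization over translations in a viscous problem, see \cite{Orb}.)

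\emph{Removal of the shifts.} As in \cite{CKV,CFK}, we compare $U$ with a front tracking solution whose shocks are shifted, and as in \cite{CFK} we compare the latter with an unshifted one. We give a direct proof of this second comparison that allows large waves.

Write $\|g\|_{BV}=\sup|g|+\mathrm{TV}(g)$. A jump is \emph{solvable} if its Riemann problem has a Lax solution with values in $\mathcal V$. For $p=v^{-\gamma}$ this says that the jump opens no vacuum. A function is \emph{admissible} if it is in $BV(\R)$, takes values in a box, and has only solvable jumps.

\begin{theorem}[Main theorem -- Kruzhkov's estimate, uniformly in time]\label{main}
Let $R^0$ be a solvable Riemann datum of any size, possibly constant. There is $\epsilon>0$ such that each $\bar U^0$ with $\|\bar U^0-R^0\|_{BV}\le\epsilon$ has a global $BV$ entropy solution $\bar U$ with the following property. For every box $\K$ there are $L,r>0$, depending only on $p$, $R^0$ and $\K$, such that \eqref{kruzhkov} holds for all $T>0$, all $x_1<x_2$ and all $U\in\Sol_\K(T)$.
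\end{theorem}

\begin{theorem}[Large variation]\label{large}\hfill
\begin{enumerate}
\item[(a)] Every admissible $\bar U^0$ has a local in time $BV$ entropy solution $\bar U$ with the following property. For every box $\K$ there are $T_0,L,r>0$ such that \eqref{kruzhkov} holds for all $T\le T_0$, all $x_1<x_2$ and all $U\in\Sol_\K(T)$.
\item[(b)] Let $\bar U$ be piecewise regular on $[0,T]$ (Definition \ref{piecewise}). For every box $\K$ and bounded interval $O$ there are $L>0$ and a bounded interval $O'$ such that
\[
\sup_{t\le T}\|U(t)-\bar U(t)\|_{L^1(O)}\le L\|U^0-\bar U^0\|_{L^1(O')}\qquad\text{for all }U\in\Sol_\K(T).
\]
\end{enumerate}
\end{theorem}

\begin{remark}\hfill
\begin{itemize}
\item The existence of $\bar U$ is classical \cite{Gli,Chern,Sch}. What is new is the estimate. It contains no shift, and its exponent $1$ is optimal.
\item With $\bar U^0=R^0$, an arbitrarily large integrable perturbation of Riemann data stays within a fixed multiple of its initial $L^1$ distance from the Riemann solution for all time, provided its values stay in a box.
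\item An entropy solution whose time slices are admissible is the only entropy solution with its initial data. Indeed, the set of times up to which two solutions agree is closed, and (a) extends it.
\item Unlike \cite{Kr,CKV,CFK}, we use more than one entropy inequality. We also exclude vacuum, and we do not address global $BV$ bounds for arbitrary data.
\end{itemize}
\end{remark}

Section \ref{s:hyp} collects the hypotheses and the results we quote. Section \ref{s:lem} introduces the entropy with a corner, and Section \ref{s:shift} constructs the shift. Section \ref{s:ft} contains the two comparisons with front tracking solutions. The theorems are proved in Section \ref{s:proof}. The interaction estimates are in the Appendix.

\section{Hypotheses on the system}\label{s:hyp}

Our only hypothesis on the system is
\[
(\mathcal H):\qquad p\in C^\infty(0,\infty),\qquad p'<0,\qquad p''>0 .
\]
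Define $m(v,v')>0$ by $m(v,v')^2=-\int_0^1p'(v+t(v'-v))\,dt$, and put $m(v)=m(v,v)$. Both partial derivatives of $m$ are negative. The characteristic speeds and the Riemann invariants are
\[
\lambda_1=-m(v),\quad\lambda_2=m(v),\qquad w_1=u+\int^vm,\quad w_2=u-\int^vm .
\]
Changing $p$ outside a large compact interval affects none of our statements. We may therefore assume that $w=(w_1,w_2)$ maps $\mathcal V$ onto $\R^2$. Write $\partial_i=\partial/\partial w_i$. Then $\partial_u=\partial_1+\partial_2$ and $\partial_1\lambda_1>0$, and entropy pairs are characterized by $\partial_iQ=\lambda_i\partial_iE$.

The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two families, so we state results for the first family only. The \emph{strength} of an $i$-wave is $\sigma=|[w_i]|$, where brackets denote the right value minus the left value. The side \emph{ahead} of a wave is the left for a 1-wave and the right for a 2-wave. Across a 1-rarefaction $w_2$ is constant and $w_1$ increases. Across a rarefaction of either family $[u]=\sigma/2$.

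The 1-shocks with left state $U=(v,u)$ have right states $(v',u-m(v,v')(v-v'))$, $v'<v$, and speeds $-m(v,v')$. Along this curve
\begin{equation}\label{slope}
\frac{dw_1}{dv'}=\frac{(m(v')+m(v,v'))^2}{2m(v,v')},\qquad
\frac{dw_2}{dv'}=\frac{(m(v')-m(v,v'))^2}{2m(v,v')}.
\end{equation}
We parametrize the curve by its strength $\tau$, and write $S_U(\tau)$ for the right state and $s_U(\tau)$ for the speed. The functions $v$, $u$, $w_1$, $w_2$ strictly decrease along the curve. In particular, an arc whose endpoints are in a box stays in the box. Moreover $s_U'<0$, and
\begin{equation}\label{expand}
s_U(\tau)=\lambda_1(U)-\tfrac12\partial_1\lambda_1(U)\tau+O(\tau^2),\qquad
w_2(S_U(\tau))=w_2(U)+\tau^3g(U,\tau)
\end{equation}
with $g$ smooth. Every Rankine--Hugoniot discontinuity that satisfies the energy inequality is a 1-shock or a 2-shock \cite{Daf}.

We quote two results on the structure of entropy solutions. The \emph{rescalings} of $U$ at $(x,t)$ are the functions $(x',t')\mapsto U(x+\rho x',t+\rho t')$, with $\rho\downarrow0$.

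\begin{proposition}\label{structure}
Let $U\in\Sol_\K(T)$ and $\mu=-\partial_t\eta(U)-\partial_xq(U)\ge0$.
\begin{enumerate}
\item[(i)] \emph{(Talamini \cite{Tal2}.)} For every Lipschitz curve $x=h(t)$ there are traces $U_\pm(t)$ with
\[
\operatorname*{ess\,lim}_{y\downarrow0}\int|U(h(t)\pm y,t)-U_\pm(t)|\,dt=0 .
\]
For a.e.\ $t$, the rescalings at $(h(t),t)$ converge in $L^1_{\rm loc}$ to the function equal to $U_-(t)$ for $x'<\dot h(t)t'$ and to $U_+(t)$ for $x'>\dot h(t)t'$.
\item[(ii)] \emph{(Ancona, Marconi and Talamini \cite{AMT}.)} $U$ has vanishing mean oscillation at every point outside
\[
J=\Big\{(x,t):\limsup_{\rho\to0}\rho^{-1}\mu(B_\rho(x,t))>0\Big\}.
\]
Hence, at such a point, a sequence of rescalings converges in $L^1_{\rm loc}$ to a constant.
\end{enumerate}
\end{proposition}

These theorems concern bounded solutions of genuinely nonlinear $2\times2$ systems, on a rectangle in Riemann coordinates, whose entropy productions are measures. The first assertion of (i) also requires $\sup\lambda_1<\inf\lambda_2$. All this holds here. Indeed, $C\|E\|_{C^2}\eta\pm E$ is convex on $\K$, so the production of any entropy $E$ is bounded by $C\|E\|_{C^2}\mu$. The Strong Trace Property of \cite{LV,Kr,CKV} differs from (i) in having a supremum over $y$ inside the integral. We do not use it.

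\begin{definition}\label{piecewise}
An entropy solution $\bar U$ is \emph{piecewise regular} on $[0,T]$ if every $\bar U(t)$ is admissible and the following holds at each $(x_0,t_0)$ with $0<t_0\le T$. There are $n\ge0$ curves $\xi_1(t)<\dots<\xi_n(t)$, defined for $t<t_0$ close to $t_0$, of class $C^1$ up to $t_0$, and ending at $x_0$. There are states $b_0,\dots,b_n$ such that $(b_{j-1},b_j)$ is a shock of speed $\dot\xi_j(t_0)$. The step function $R_t$ with values $b_j$ and jumps at the points $\xi_j(t)$ satisfies
\[
\lim_{\rho\to0}\ \limsup_{t\uparrow t_0}\ \|\bar U(t)-R_t\|_{BV(x_0-\rho,x_0+\rho)}=0 .
\]
\end{definition}

This allows centered rarefactions, the formation of shocks with zero initial strength, and collisions of any finite number of shocks of any size. It excludes a compression wave of positive strength focusing at one point.

\section{Technical lemmas}\label{s:lem}

Fix a compact set $\B\subset\mathcal V$ of base states and a box $\K$ containing $\B$ in its interior. In this section the constants $c,C>0$ depend only on $\B$ and $\K$, and the speed $\lambda$ ranges over a bounded set.

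The entropy equation is $2m\,\partial_1\partial_2E+\partial_2m\,\partial_1E+\partial_1m\,\partial_2E=0$. Let $\Theta$ solve it on $\R^2$ with the Goursat data $\Theta=0$ on $\{w_1=0\}$ and $\Theta=\text{const}\cdot w_1$ on $\{w_2=0\}$. On $\{w_1=0\}$ the equation reads $\partial_2(\sqrt m\,\partial_1\Theta)=0$. So we can choose the constant, and the flux $\Xi$, in such a way that
\begin{equation}\label{theta}
\Theta=\Xi=0,\qquad\partial_1\Theta=m^{-1/2}\qquad\text{on }\{w_1=0\}.
\end{equation}
Now regard $\Theta$ and $\Xi$ as functions of $(v,u)$. For $b=(v_b,u_b)\in\B$ put $z=w(U)-w(b)$ and $N=m(v_b)^{-1/2}$. By Galilean invariance and reflection,
\[
(\Theta_1,\Xi_1)=(\Theta,\Xi)(v,u-w_1(b)),\qquad(\Theta_2,\Xi_2)=(-\Theta,\Xi)(v,w_2(b)-u)
\]
are entropy pairs. The $i$-th pair vanishes on $\{z_i=0\}$, and $\Theta_i=Nz_i(1+O(|z|))$. Hence
\begin{equation}\label{edef}
K_b=\sgn(z_1)\Theta_1+\sgn(z_2)\Theta_2\qquad\text{and}\qquad e_b=\eta(\cdot|b)+\theta K_b\quad(\theta>0)
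\end{equation}
are Lipschitz entropies. We normalize their fluxes, and that of $\eta(\cdot|b)$, to vanish at $b$. The flux of an entropy relative to the speed $\lambda$ is $Q-\lambda E$. We denote it by $F_b^\eta(U;\lambda)$, $F_b^K(U;\lambda)$ and $F_b(U;\lambda)$ for $\eta(\cdot|b)$, $K_b$ and $e_b$ respectively. All these functions are Lipschitz in $(U,b)$.

\begin{lemma}[An entropy with a corner]\label{corner}
There is $\theta_1\in(0,1]$ such that the following holds for $0<\theta\le\theta_1$. The entropy $e_b$ is convex on $\K$, and remains so if either sign in \eqref{edef} is replaced by a constant $\pm1$. Every solution in $\Sol_\K(T)$ satisfies \eqref{entropy} for $e_b$. On $\K$,
\begin{gather}
F^K_b=N\sum_i(\lambda_i(b)-\lambda)|z_i|+O(|z|^2),\qquad\partial_ie_b=\theta N\sgn z_i+O(|z|),\label{corner1}\\
c\theta|z|\le e_b\le C|z|,\qquad|F_b|\le C|z|.\label{corner2}
\end{gather}
\end{lemma}

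\begin{proof}
By \eqref{theta}, near the line $\{z_i=0\}$ we have $\sgn(z_i)\Theta_i=\max(\Theta_i,-\Theta_i)$. Thus $e_b$ is locally a maximum of some of the functions $\eta(\cdot|b)\pm\theta\Theta_1\pm\theta\Theta_2$. For small $\theta$ these are convex on a neighborhood of $\K$. Averaging $e_b$ over small translations in $u$ gives smooth convex entropies that converge uniformly to $e_b$, together with their fluxes. This gives \eqref{entropy}. Taylor's formula gives \eqref{corner1} and $K_b=N(|z_1|+|z_2|)+O(|z|^2)$. Since $\eta(U|b)\ge c|z|^2$, \eqref{corner2} follows.
\end{proof}

When $(b_L,b_R)$ is a wave, we abbreviate $e_{b_L}$, $F_{b_R}$, \dots\ to $e_L$, $F_R$, \dots. Unless stated otherwise, $z$ and $N$ then refer to $b_L$.

\begin{lemma}[Change of base state]\label{base}
Let $b_L,b_R\in\B$ be joined by a 1-shock or a 1-rarefaction of strength $\sigma$. For $U\in\K$ and $\lambda=\lambda_1(b_L)$,
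\begin{equation}\label{base1}
F^\eta_R-F^\eta_L=-[u]\,p(v|v_L)+O(\sigma^2),\qquad|F^K_R-F^K_L|\le C\sigma(|z_2|+|z|^2+\sigma).
\end{equation}
For a shock we also have
\begin{equation}\label{base2}
e_L-e_R=\theta N(|z_1|-|z_1+\sigma|)+O(\sigma(|z|+\sigma)).
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla_bF_b^\eta=-\nabla^2\eta(b)\big(f(U)-f(b)-\lambda(U-b)\big)$ and $b_R-b_L=[u](1/m(v_L),1)+O(\sigma^2)$. Multiplying the two gives the first formula.

The second term of $K_b$ depends on $b$ only through $w_2(b)$, which changes by $O(\sigma^3)$. The first term depends only on $k=w_1(b)$. The $k$-derivatives of this term and of its relative flux are
\[
-\sgn(w_1-k)\,\partial_u\Theta_1\qquad\text{and}\qquad-\sgn(w_1-k)\,H,\qquad H=\partial_u\Xi_1-\lambda\partial_u\Theta_1 .
\]
Since $\partial_u\Theta_1=N+O(|z|+\sigma)$, integration in $k$ gives \eqref{base2}. At $U=b_L$, $k=w_1(b_L)$ we have $H=\sum_i(\lambda_i-\lambda)\partial_i\Theta_1=0$. At the same point $\partial_1H=(\lambda_1-\lambda)\partial_1\partial_u\Theta_1=0$, because $(\partial_u\Theta_1,\partial_u\Xi_1)$ is again an entropy pair. Hence $H=O(|z_2|+|z|^2+\sigma)$, which completes the proof.
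\end{proof}

\begin{lemma}[Rarefaction fronts]\label{rarefaction}
There are $\kappa_1,\kappa_2>0$ such that, after decreasing $\theta_1$, the following holds. If $b_L,b_R\in\B$ are joined by a 1-rarefaction of strength $\sigma$ and $\lambda=-m(v_L,v_R)$, then for $\theta\le\theta_1$,
\[
e^{-\kappa_1\sigma}\big(F_R^\eta+\theta e^{-\kappa_2\sigma}F_R^K\big)-\big(F_L^\eta+\theta F_L^K\big)\le C\sigma^2\qquad\text{on }\K.
\]
\end{lemma}

\begin{proof}
Up to $O(\sigma^2)$ we may replace $\lambda$ by $\lambda_1(b_L)$. By \eqref{base1} the left side is then at most
\[
-\sigma\Big(\tfrac12p(v|v_L)+\kappa_1F_L^\eta\Big)+\theta\sigma\Big(C|z_2|+C|z|^2-(\kappa_1+\kappa_2)F_L^K\Big)+O(\sigma^2).
\]
We have
\[
F_L^\eta=(p(v)-p(v_L))(u-u_L)+m(v_L)\eta(U|b_L)\ge c|u-u_L|^2-C|v-v_L|^2.
\]
So for small $\kappa_1$ the first bracket is at least $c|z|^2$. By \eqref{corner1}, $F_L^K\ge c|z_2|-C|z|^2$. So for large $\kappa_2$ the second bracket is at most $C|z|^2$. Now take $\theta_1$ small.
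\end{proof}

Formula \eqref{lax} below goes back to Lax; for its use in a-contraction see \cite{KV,Kr}. Since $s_U'<0$, the speed may be used as the parameter on a shock curve.

\begin{lemma}[Dissipation along a shock curve]\label{laxlemma}
Let $E$ be a smooth entropy or one of the $e_b$, with relative flux $F$. Along $S=S_U(\tau)$, $\lambda=s_U(\tau)$, except at two points at most,
\begin{equation}\label{lax}
\frac{d}{d\lambda}\big(F(S;\lambda)-F(U;\lambda)\big)=E(U|S).
\end{equation}
Moreover, after decreasing $\theta_1$, let $b_L$ and $b_R=S_{b_L}(\sigma)$ be in $\B$, and let $0\le\tau\le\operatorname{osc}_\K w_1$. Then for $\theta\le\theta_1$,
\begin{equation}\label{lax2}
F_R\big(S_{b_L}(\tau);s_{b_L}(\tau)\big)\le-c\,\theta\sigma|\tau-\sigma|.
\end{equation}
\end{lemma}

\begin{proof}
The Rankine--Hugoniot relation gives $(\nabla f(S)-\lambda)\,dS/d\lambda=S-U$, and $\nabla F=\nabla E\,(\nabla f-\lambda)$. This proves \eqref{lax}, since the curve meets each line $\{z_i=0\}$ at most once.

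For \eqref{lax2}, let $\Theta_i$ and $N$ refer to $b_R$, and put $E_\pm=\eta(\cdot|b_R)\pm\theta(\Theta_1+\Theta_2)$. Both $w_1$ and $w_2$ decrease along $S=S_{b_L}(\tau)$. So $e_R$ and its flux agree there with $E_+$ and its flux for $\tau<\sigma$, and with $E_-$ and its flux for $\tau>\sigma$. Since $\nabla E_\pm(b_R)=\pm2\theta N\nabla u$, \eqref{lax} gives
\[
\frac{d}{d\lambda}F_R(S;\lambda)=E_\pm(b_L|S)-E_\pm(b_L|b_R)\mp2\theta N(u_L-u_R).
\]
Next, $\frac{d}{d\tau}E_\pm(b_L|S)=S'\cdot\nabla^2E_\pm(S)(S-b_L)\ge(c-C\theta)\tau\ge0$, because $\nabla^2\eta$ is diagonal and both components of $S'$ are negative. Therefore $dF_R/d\lambda\le-c\theta\sigma$ for $\tau<\sigma$, and $dF_R/d\lambda\ge c\theta\sigma$ for $\tau>\sigma$. As $F_R=0$ at $\tau=\sigma$, \eqref{lax2} follows.
\end{proof}

By \eqref{lax}, a shock with end states in a box satisfies \eqref{entropy} for all entropies convex on that box.

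\section{Construction of the shift}\label{s:shift}

Fix $\theta_0\in(0,\theta_1]$. From now on constants may also depend on $\theta_0$. Let $\theta\in[\theta_0,\theta_1]$, and let $b_L,b_R\in\B$ form a 1-shock of strength $\sigma$ and speed $s$. For $\kappa>0$ put
\[
D(U_-,U_+,\lambda)=F_R(U_+;\lambda)-(1+\kappa\sigma)F_L(U_-;\lambda),\qquad G=(1+\kappa\sigma)e_L-e_R .
\]
Note that $\partial_\lambda D(U,U,\lambda)=G(U)$. The goal of this section is the following.

\begin{proposition}[Existence of the shift]\label{shift}
There are $\kappa,c_0>0$ and $\Lambda>1$, independent of $\theta$ and of the shock, with the following property. For every $U\in\Sol_\K(T)$ and every $(x_0,t_0)\in\R\times[0,T)$ there is a Lipschitz curve $h$ on $[t_0,T]$, with $h(t_0)=x_0$ and $-\Lambda\le\dot h\le-1/\Lambda$, along which
\begin{equation}\label{dissipation}
D(U_-(t),U_+(t),\dot h(t))\le-c_0\,\sigma\,|\dot h(t)-s|\qquad\text{for a.e. }t.
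\end{equation}
\end{proposition}

It rests on an inequality between states.

\begin{proposition}\label{algebraic}
There are $\kappa,\delta,c>0$, independent of $\theta$ and of the shock, such that
\[
D\big(U,S_U(\tau),s_U(\tau)\big)\le-c\,\sigma\,|s_U(\tau)-s|
\]
whenever $\tau\ge0$, the states $U$ and $S_U(\tau)$ are in $\K$, and $G(U)\le\delta\sigma$.
\end{proposition}

\subsection{Proof of Proposition \ref{algebraic}}
Write $\Delta(\lambda)$ for the left side, where $\lambda=s_U(\tau)$. We choose a large $A$, a small $\delta\le1$, a small $\sigma_0$ and a large $\kappa$, in this order. The constants $c,C$ do not depend on $\delta$, $\sigma_0$ or $\kappa$.

Since $|e_L-e_R|\le C\sigma$, the hypothesis gives $\kappa\sigma e_L(U)\le C\sigma$. Using also $s=s_{b_L}(\sigma)$, we get
\begin{equation}\label{near}
|z|\le C/\kappa,\qquad|s_U(\tau)-s|\le C(|\tau-\sigma|+|z|).
\end{equation}

\step1 \emph{Shocks with $\sigma\ge\sigma_0$.} By \eqref{lax2} and Lipschitz continuity,
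\[
F_R(S_U(\tau);\lambda)\le-c\sigma|\tau-\sigma|+C|z| .
\]
By \eqref{corner1} and \eqref{corner2},
\[
F_L(U;\lambda)=F_L(U;\lambda_1(b_L))+(\lambda_1(b_L)-\lambda)e_L(U)\ge c\tau|z|-C|z|^2.
\]
Let $\kappa$ be large in terms of $\sigma_0$. If $\tau\ge\sigma/2$, these bounds give $\Delta\le-c\sigma|\tau-\sigma|-|z|$. If $\tau\le\sigma/2$, they give $\Delta\le-c\sigma^2+C/\kappa\le-c\sigma^2/2$. In both cases \eqref{near} concludes.

\step2 \emph{A reduction for $\sigma\le\sigma_0$.} Now $\iota:=|z|+\sigma$ is as small as we wish. By \eqref{base2},
\begin{equation}\label{G}
G(U)=\theta N(|z_1|-|z_1+\sigma|)+\kappa\sigma e_L(U)+O(\iota\sigma).
\end{equation}
For small $\delta$ this forces $z_1>-3\sigma/4$. Put $\tau_*=z_1+\sigma>\sigma/4$ and $\lambda_*=s_U(\tau_*)$. At $\tau=\tau_*$ the shock curve crosses the line $\{w_1=w_1(b_R)\}$, where $e_R$ has a corner. By \eqref{lax},
\begin{equation}\label{derivative}
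\Delta'(\lambda)=G(U)+e_R(U|S_U(\tau)).
\end{equation}

Let $\tau>\tau_*$, and let $\hat e$ be the convex entropy obtained from $e_R$ by replacing the first sign in \eqref{edef} by $-1$. Then $e_R=\hat e$ near $S_U(\tau)$, while $e_R(U)=\hat e(U)+2\theta N\tau_*(1+O(\iota))$. Hence
\[
\Delta'(\lambda)\ge\theta N(|z_1|-\tau_*+2\tau_*)-C\iota\tau_*\ge c\sigma\qquad\text{for }\lambda<\lambda_* .
\]
It therefore suffices to prove the proposition for $\lambda\in[\lambda_*,\lambda_1(U)]$. This interval has length $O(\tau_*)$.

Let $P_b(y)$ be the value of $F_b(\cdot;\lambda_*)$ at the state with Riemann coordinates $w(b)+(0,y)$. It is smooth in $(b,y)$ on each side of $y=0$, and vanishes at $y=0$. With \eqref{corner1} we get, for small $y$ and $y'$,
\begin{equation}\label{P}
P_b(y)\ge c|y|,\qquad|P_{b_R}(y')-P_{b_L}(y)|\le C|y'-y|+C\sigma|y| .
\end{equation}
Next consider the states $w(b_L)+(y,z_2)$ with $y$ between $0$ and $z_1$. Put $\ell=\partial_1\lambda_1(U)$. By \eqref{expand} and \eqref{corner1}, at these states
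\[
\partial_1F_L=(\lambda_1-\lambda_*)\,\partial_1e_L=\Big(\ell\big(y-z_1+\tfrac12\tau_*\big)+O(\tau_*^2)\Big)\big(\theta N\sgn y+O(|z|)\big).
\]
Integrating in $y$ gives
\begin{equation}\label{FL}
F_L(U;\lambda_*)=P_{b_L}(z_2)+\tfrac12\theta N\ell\,\sigma|z_1|+O(\iota\tau_*|z_1|).
\end{equation}

\step3 \emph{The case $\sigma\le\sigma_0$, $z_1\ge A\sigma$.} Here $\tau_*\le2z_1$ and $\kappa\iota\le C$. So \eqref{FL} gives
\[
-\kappa\sigma F_L(U;\lambda_*)\le-c\kappa\sigma|z_2|+C\sigma z_1^2 .
\]
By \eqref{base1},
\[
(F_R-F_L)(U;\lambda_*)\le C\sigma(|z_2|+|z|^2+\sigma)+(\lambda_*-\lambda_1(b_L))(e_L-e_R)(U).
\]
Moreover $(e_L-e_R)(U)=-\theta N\sigma(1+O(\iota))$ and $\lambda_*-\lambda_1(b_L)=\ell z_1/2+O(|z_2|+|z|^2+\sigma)$. Adding up, for large $A$ and $\kappa$,
\[
D(U,U,\lambda_*)\le-c\sigma z_1-c\kappa\sigma|z_2|+C\sigma(|z_2|+|z|^2+\sigma)\le-c\sigma|z|.
\]
Let $\lambda\in[\lambda_*,\lambda_1(U)]$. The entropy inequality for $e_R$ across the shock $(U,S_U(\tau))$ gives
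\[
\Delta(\lambda)\le D(U,U,\lambda)=D(U,U,\lambda_*)+(\lambda-\lambda_*)G(U)\le-(c-C\delta)\sigma|z| .
\]
Since $|\lambda-s|\le C|z|$, this suffices for small $\delta$.

\step4 \emph{The case $\sigma\le\sigma_0$, $z_1\le A\sigma$.} Constants may now depend on $A$, and $\tau_*\le C\sigma$. Apply \eqref{expand} to $(U,\tau_*)$ and to $(b_L,\sigma)$. This gives
\[
w(S_U(\tau_*))-w(b_R)=\big(0,\ z_2+O(\sigma^2|z|)\big).
\]
Put $Y=(1+\kappa\sigma)|z_1|+\kappa|z_2|$. By \eqref{P} and \eqref{FL},
\[
\Delta(\lambda_*)\le C\sigma|z_2|+C\sigma^2|z|-c\kappa\sigma|z_2|-c(1+\kappa\sigma)\sigma|z_1|\le-c\sigma Y .
\]
For $\tau<\tau_*$ the states $U$ and $S_U(\tau)$ lie on the same side of $\{w_1=w_1(b_R)\}$. If they lie on opposite sides of $\{w_2=w_2(b_R)\}$, they are within $O(\sigma^3)$ of that line. So $e_R(U|S_U(\tau))\le C\sigma^2$. Then \eqref{derivative}, \eqref{G} and the hypothesis give
\[
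\Delta'(\lambda)\le\min\{\delta\sigma,\ -\theta N\sigma+CY\}+C\iota\sigma\qquad\text{on }(\lambda_*,\lambda_1(U)).
\]
Fix a small $c_1>0$. If $Y\le c_1\sigma$, then $\Delta'\le-c\sigma$, so $\Delta(\lambda)\le-c\sigma(Y+\lambda-\lambda_*)$. If $Y\ge c_1\sigma$, then $\lambda-\lambda_*\le CY$, so $\Delta(\lambda)\le-(c-C\delta-C\iota)\sigma Y$. In both cases we conclude from $|\lambda-s|\le CY+\lambda-\lambda_*$. \qed

\subsection{Proof of Proposition \ref{shift}}
Take $\kappa$ and $\delta$ from Proposition \ref{algebraic}. Put $\mathcal I=[-\Lambda,-1/\Lambda]$, with $\Lambda$ so large that all speeds of the first family in $\K$ lie in the interior of $\mathcal I$. Call a point \emph{regular} if some sequence of rescalings at that point converges in $L^1_{\rm loc}$ to a constant or to a single shock through the origin. By Proposition \ref{structure}, all points outside $J$ are regular, and so is almost every point of any Lipschitz graph $x=h(t)$.

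\step1 \emph{A good direction at a regular point.} We claim that for each such limit there is $\lambda\in\mathcal I$ with
\begin{equation}\label{direction}
D(W_-,W_+,\lambda)\le-2c_0\sigma|\lambda-s|,
\end{equation}
where $W_\pm$ are the values of the limit on the two sides of the ray $x'=\lambda t'$, $t'>0$.

Let $W$ be the left state of the limit. If $G(W)>\delta\sigma$, take $\lambda=-\Lambda$. Then $W_\pm=W$, and for large $\Lambda$,
\[
D(W,W,-\Lambda)=D(W,W,s)-(\Lambda+s)G(W)\le C\sigma-\delta\sigma(\Lambda+s)\le-\tfrac12\delta\sigma(\Lambda+s).
\]
Now let $G(W)\le\delta\sigma$. If the limit is a 1-shock, let $\lambda$ be its speed. If it is a constant or a 2-shock, let $\lambda=\lambda_1(W)$, so that $W_\pm=W$. In both cases Proposition \ref{algebraic} applies. This proves \eqref{direction} for small $c_0$.

\step2 \emph{Generic minimizers are regular.} Let $\Gamma(x,t)=\int_0^xG(U(y,t))\,dy$. We claim that for a.e.\ $t$ the following holds for all but countably many $\xi\in\R$: if $x$ is a local minimizer of $x\mapsto\Gamma(x,t)-\xi x$, then $(x,t)$ is regular.

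The entropy $G$ is a difference of convex entropies, so its production $\mu_G$ is a Radon measure. For $\xi\in\mathbb Q$ and $n\in\mathbb N$, let $\Sigma_{\xi,n}$ be the set of $(x,t)$ with $1/n<t<T-1/n$ such that
\[
\Gamma(x+y,t)-\Gamma(x,t)\ge\xi y+\frac{|y|}n,\qquad|\mu_G|\big([x-1,x+1]\times[t-\rho,t+\rho]\big)\le n\rho
\]
for all $|y|\le1/n$ and $0<\rho\le1/n$. Let $(x,t)$ and $(x',t')$ be points of $\Sigma_{\xi,n}$ within distance $1/n$. Adding the first inequalities at the two points, and using the balance law for $G$, we find
\[
\frac2n|x-x'|\le\Big|\int_x^{x'}\big(G(U(y,t))-G(U(y,t'))\big)\,dy\Big|\le(C+n)|t-t'|.
\]
So $\Sigma=\bigcup\Sigma_{\xi,n}$ is covered by countably many Lipschitz graphs.

Consequently a.e.\ $t$ has three properties. First, all points of $\Sigma$ at time $t$ are regular. Second, for every $x$ the bound on $\mu_G$ holds for large $n$, by differentiation of measures on the $t$-axis. Third, the slice of $J$ at time $t$ is countable, since $J$ has $\sigma$-finite one-dimensional Hausdorff measure. Fix such a $t$. A point that is a local minimizer for two values of $\xi$ lies in $\Sigma$, and so is regular. Thus each of the countably many non-regular points excludes at most one $\xi$. This proves the claim.

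\step3 \emph{One time step.} Put $E_L=(1+\kappa\sigma)e_L$ and $E_R=e_R$, with fluxes $Q_L$ and $Q_R$. For a Lipschitz curve $h$, let $\mathfrak m_h$ be the space-time divergence of the field equal to $(E_L,Q_L)(U)$ for $x<h(t)$ and to $(E_R,Q_R)(U)$ for $x>h(t)$. This measure is nonpositive off the graph of $h$. On the graph it equals $D(U_-,U_+,\dot h)\,dt$.

Translate $(x_0,t_0)$ to the origin. Fix a time step $\tau>0$ and put $l=2\Lambda\tau$. We claim that some segment $h(t)=\lambda t$, with $\lambda\in\mathcal I$, satisfies
\begin{equation}\label{onestep}
\mathfrak m_h\big((-l,l)\times(0,\tau)\big)+c_0\sigma\tau|\lambda-s|\le0 .
\end{equation}
The first term equals $\mathcal G(\lambda\tau,\tau)-\mathcal G(0,0)$, where
\[
\mathcal G(x,t)=\int_{-l}^xE_L(U(t))+\int_x^lE_R(U(t))+\int_0^t\Big(Q_R(U(l-,t'))-Q_L(U(-l+,t'))\Big)dt'.
\]
The function $\mathcal G$ is continuous, is Lipschitz in $x$, and differs from $\Gamma$ by a function of $t$. By the entropy inequalities, $\mathcal G-Ct$ is nonincreasing in $t$. For $\gamma\in[c_0,2c_0]$ put
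\[
\phi(t,\gamma)=\min_{x\in t\mathcal I}\big(\mathcal G(x,t)+\gamma\sigma|x-st|\big).
\]
This function is continuous. Moving a minimizer with speed $s$ shows that $\phi-Ct$ is nonincreasing in $t$.

A minimizer $x$ either lies on one of the lines $x=-\Lambda t$, $x=st$, $x=-t/\Lambda$, or is a local minimizer of $\Gamma\pm\gamma\sigma x$. By Step 2, for a.e.\ $t$ and all but countably many $\gamma$, the point $(x,t)$ is regular. Let $\rho_k$ be the corresponding scales, and let $\lambda$ be given by Step 1. Then
\begin{equation}\label{descent}
\limsup_k\frac{\mathcal G(x+\lambda\rho_k,t+\rho_k)-\mathcal G(x,t)}{\rho_k}\le D(W_-,W_+,\lambda).
\end{equation}
To see this, translate the segment joining the two points by $-y\rho_k$ and by $y\rho_k$. Use the entropy inequality for $E_L$ to the left of the first translate, and that for $E_R$ to the right of the second. The part in between contributes $O(y\rho_k)$ to $\mathcal G$. Average over $y\in(0,y_0)$, let $k\to\infty$, and then let $y_0\to0$.

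The point $x+\lambda\rho_k$ belongs to $(t+\rho_k)\mathcal I$, and the penalty grows by at most $\gamma\sigma|\lambda-s|\rho_k$. By \eqref{direction} and \eqref{descent}, the lower right derivative of $\phi(\cdot,\gamma)$ at $t$ is nonpositive. By Fubini's theorem there is a $\gamma$ for which this holds at a.e.\ $t$. Since $\phi-Ct$ is nonincreasing, it follows that $\phi(\tau,\gamma)\le\phi(0,\gamma)=\mathcal G(0,0)$. This gives \eqref{onestep}.

\step4 \emph{Passage to the limit.} Take $\tau=(T-t_0)/n$ and repeat Step 3 to obtain a polygon $h_n$. Let $\mathfrak n$ be $\mathfrak m_{h_n}$ plus the measure $c_0\sigma|\dot h_n-s|\,dt$ on the graph of $h_n$. Outside the $n$ rectangles of Step 3 we have $\mathfrak n\le0$. On each rectangle, $\mathfrak n$ has nonpositive total mass, and its positive part has mass $O(\tau)$. So for a Lipschitz test function $\varphi\ge0$, each rectangle contributes at most $C\operatorname{Lip}(\varphi)\tau^2$ to $\int\varphi\,d\mathfrak n$.

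A subsequence of the $h_n$ converges uniformly to a curve $h$ with $\dot h\in\mathcal I$. Then $\mathfrak m_{h_n}\to\mathfrak m_h$ in distributions. By weak lower semicontinuity,
\[
\int\varphi\,d\mathfrak m_h+c_0\sigma\int\varphi(h(t),t)\,|\dot h-s|\,dt\le0\qquad\text{for all }\varphi\ge0.
\]
Restricting this inequality between measures to the graph of $h$ gives \eqref{dissipation}. \qed

\section{Front tracking with shifts}\label{s:ft}

A \emph{pattern} is a step function $R^0$ of one of two kinds:
\begin{itemize}
\item[(O)] a solvable Riemann datum, with its jump (if any) at $x=0$;
\item[(I)] a function with finitely many jumps, each of which is a shock.
\end{itemize}
Kind (I) is needed only for Theorem \ref{large}(b). Let $\B$ be a compact neighborhood of the range of the Riemann solutions of $R^0$. In this section constants depend on the values of $R^0$, but not on the positions of its jumps.

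Let $\psi^0$ be a step function with $\|\psi^0-R^0\|_{BV}\le\epsilon$, and let $0<\nu\le\epsilon$. A \emph{tracking solution} $\psi$ is built as follows.

At $t=0$ we solve all Riemann problems, and cut each rarefaction into the least number of \emph{rarefaction fronts} of strength at most $\nu$. The shocks that perturb shocks of the pattern are called \emph{strong}. The fronts that make up the perturbed rarefactions of the pattern are called \emph{fan fronts}. At an interaction, an outgoing front inherits these labels from an incoming front of the same family and type. All other fronts are \emph{weak}. Weak fronts and fan fronts are \emph{small}.

A front $\alpha$ has a position $x_\alpha$, a strength $\sigma_\alpha$, and a \emph{nominal speed} $s_\alpha=\mp m(v_L,v_R)$. Rarefaction fronts move at their nominal speed. Shocks follow arbitrary Lipschitz curves, chosen anew after each interaction. We require only that 1-shocks move left and 2-shocks move right, with speeds bounded away from $0$ and $\infty$. We call $\psi$ \emph{unshifted} if all speeds are nominal. The \emph{cost} of $\psi$ is
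\[
\mathcal C(t)=\int_0^t\sum_\alpha\sigma_\alpha|\dot x_\alpha-s_\alpha|\,dt' .
\]

When two fronts meet we solve the Riemann problem exactly. Outgoing rarefactions are cut as above, with one exception: when two small fronts meet, a rarefaction that continues an incoming rarefaction front is not cut.

If several pairs of consecutive fronts are in contact at the $k$-th interaction time, we first open all contacts but one. We do so by moving fronts to the right, without decreasing any gap, by a total of at most $\nu2^{-k}$. In case (O) these moves are also so small that the strong and fan fronts of the first family stay in $\{x<0\}$. Together, the moves change each functional used below by $O(\nu)$, and we absorb this in the error terms.

The \emph{amount} $I$ of an interaction is $\sigma$ if a weak front of strength $\sigma$ meets a strong shock. For two small fronts of strengths $\sigma$ and $\sigma'$, it is $\min(\sigma,\sigma')$ if they are a shock and a rarefaction front of the same family, and $\sigma\sigma'$ otherwise. The next lemma is a Glimm-type estimate, proved in the Appendix.

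\begin{lemma}\label{glimm}
There are $M,C$, depending only on the pattern, such that the following holds for small $\epsilon$, whatever the shock curves are. The tracking solution exists for all time in case (O), and until two strong shocks meet in case (I). Interaction times do not accumulate before then. Moreover:
\begin{enumerate}
\item[(i)] The total strength is at most $M$. The total strength of the weak fronts is at most $C\epsilon$, and so is the sum of all interaction amounts. Rarefaction fronts have strength at most $2\nu$.
\item[(ii)] $\psi$ takes values in $\B$. On each interval delimited by the strong shocks and the fans, outside the fans, $\psi$ is within $C\epsilon$ of the corresponding constant state of the pattern's solution.
\item[(iii)] For Lipschitz $\chi$, the sum of $\sigma_\alpha\chi(\sigma_\alpha,s_\alpha)$ over the fronts of a given family, type and label changes by $O(I)$ at an interaction.
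\end{enumerate}
\end{lemma}

We now state the two comparisons.

\begin{proposition}[The rough solution and a shifted solution]\label{first}
Let $\K$ contain $\B$ in its interior. There are $C,r>0$ with the following property. Let $U\in\Sol_\K(T)$ and $\Omega_t=[x_1-r(T-t),x_2+r(T-t)]$. Then there is a tracking solution $\psi$ with data $\psi^0$ such that, for all $t\le T$ in its lifetime,
\[
\|U(t)-\psi(t)\|_{L^1(\Omega_t)}+\mathcal C(t)\le C\|U^0-\psi^0\|_{L^1(\Omega_0)}+C\nu(1+T).
\]
\end{proposition}

Given two tracking solutions with the same data, we call the closed interval between their $j$-th strong shocks the $j$-th \emph{strip}. In case (O) the strips are always disjoint, since the two families move in opposite directions.

\begin{proposition}[A shifted solution and the unshifted one]\label{second}
Let $\psi$ and $\bar\psi$ be tracking solutions with the same data, with $\bar\psi$ unshifted. Suppose that the strips are disjoint on $[0,T]$. If $\epsilon$ is small, then
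\[
\sup_{t\le T}\|\psi(t)-\bar\psi(t)\|_{L^1(\R)}\le C\big(\mathcal C(T)+\nu(1+T)\big).
\]
The constant $C$ and the bound on $\epsilon$ depend only on the pattern.
\end{proposition}

\subsection{Proof of Proposition \ref{first}}
Put $\theta_0=\theta_1e^{-2\kappa_2M}$ and take $\kappa$ from Proposition \ref{shift}. Let $j_\alpha=-1$ for 1-fronts and $j_\alpha=1$ for 2-fronts. Define
\[
a(x,t)=\prod_{\rm shocks}(1+\kappa\sigma_\alpha)^{j_\alpha}\prod_{\rm rar.}e^{j_\alpha\kappa_1\sigma_\alpha},\qquad
\theta(x,t)=\theta_1e^{-\kappa_2M}\prod_{\rm rar.}e^{j_\alpha\kappa_2\sigma_\alpha},
\]
where the products run over the fronts with $x_\alpha(t)<x$. Then $c\le a\le C$ and $\theta_0\le\theta\le\theta_1$, and $\theta$ does not jump at shocks. By \eqref{corner2},
\[
\mathcal E(t)=\int_{\Omega_t}a\,\big(\eta(U|\psi)+\theta K_\psi(U)\big)\,dx
\]
is comparable to $\|U(t)-\psi(t)\|_{L^1(\Omega_t)}$.

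At $t=0$ and after each interaction, let every shock in $\Omega_t$ follow the curve of Proposition \ref{shift}, or its mirror image, for the local value of $\theta$. Shocks outside $\Omega_t$ move at their nominal speed. Take $r>\Lambda$, so that fronts can only leave $\Omega_t$. By \eqref{corner2} we can also take $r$ so large that the flux of $e_b$ is bounded in absolute value by $re_b$.

Between interactions, apply the entropy inequality of Lemma \ref{corner} on each region where $\psi$ is constant, using the traces of Proposition \ref{structure}. The two ends of $\Omega_t$ give nonpositive terms. A 1-shock gives the term $a(x_\alpha+)D(U_-,U_+,\dot x_\alpha)$, which is controlled by \eqref{dissipation}. At a 1-rarefaction front, the entropy inequality along the front gives $F_R(U_+;s_\alpha)\le F_R(U_-;s_\alpha)$. So its term is at most $C\sigma_\alpha^2$, by Lemma \ref{rarefaction}. The second family is symmetric. Hence, in the sense of distributions,
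\[
\dot{\mathcal E}\le-c\,\dot{\mathcal C}+C\nu .
\]
At an interaction, $\log a$ and $\log\theta$ change by $O(I)$ uniformly in $x$, by Lemma \ref{glimm}(iii). Since $|\theta K_b|\le Ce_b$, this multiplies $\mathcal E$ by at most $e^{CI}$. As $\sum I\le C\epsilon$, the proposition follows. \qed

\subsection{Proof of Proposition \ref{second}}
We decompose the difference along the eigenvectors of the averaged matrix, as Hu and LeFloch do \cite{HL,LeF}. The functional in Step 3 is a linear variant of one of Liu and Yang \cite{LY}.

Let $(\delta v,\delta u)$ be the difference of the two solutions, let $m=m(v,\bar v)$, and put
\[
y_1=\delta u+m\,\delta v,\qquad y_2=\delta u-m\,\delta v .
\]
All sums below run over the fronts of both solutions. For a.e.\ $t$, two fronts at the same position have the same speed. We treat them as consecutive jumps, in either order.

Consider a front of either solution, with states $b_L,b_R$, strength $\sigma$ and nominal speed $s$. Let $b'=(v',u')$ be the value of the other solution there. At this front we take differences in the order ``other minus own''; the order does not affect $|y_i|$. Put
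\[
B=(B_v,B_u)=f(b')-f(b)-s(b'-b),\qquad b=b_L\text{ or }b_R.
\]
The two choices of $b$ give the same vector at a shock. At a rarefaction front they differ by $O(\sigma^3)$. On each side of the front, marked by a superscript $\mp$ when needed, we have
\[
\beta_1:=B_u+mB_v=(-m-s)y_1,\qquad\beta_2:=B_u-mB_v=(m-s)y_2 .
\]
Put $\zeta=B_u-sB_v$. With $p[\cdot,\cdot,\cdot]>0$ the second divided difference,
\begin{equation}\label{zeta}
\zeta=p[v_L,v_R,v']\,(v'-v_L)(v'-v_R),\qquad2m\zeta=(m-s)\beta_1+(m+s)\beta_2 .
\end{equation}
Let $\zeta_\pm$ be the positive and negative parts of $\zeta$. Define
\begin{gather*}
X=\sup_{t\le T}\|\psi-\bar\psi\|_{L^1},\qquad\mathcal R=\mathcal C(T)+\nu(1+T),\qquad
\mathcal D=\int_0^T\Big(\sum_{\rm small}\zeta_-+\sum_{\rm strong}|B|\Big)dt,\\
Z_w=\int_0^T\sum_{\rm weak}\sigma\zeta_+\,dt,\qquad Z_f=\int_0^T\sum_{\rm fan}\sigma\zeta_+\,dt .
\end{gather*}
Terms $O(\sigma|\dot x-s|)$ at any front, and terms $O(\sigma^2)$ at rarefaction fronts, sum and integrate to $O(\mathcal R)$. We omit them in the computations.

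Let $\Phi=\int(W_1|y_1|+W_2|y_2|)\,dx$, where the pair $(W_1,W_2)$ is a product of the following factors. The first is the scalar $\exp(k\sum j_\alpha\sigma_\alpha)$, the sum running over the small fronts to the left of $x$. Next, each strip of the first family contributes
\[
(A^2,A^2)\ \text{ahead of it},\qquad(A^{-1},A)\ \text{inside it},\qquad(1,1)\ \text{behind it}.
\]
A strip of the second family contributes the same factors with the two components exchanged. The large constants $k$ and $A$ will depend only on the pattern. Then $\Phi$ is comparable to $\|\psi-\bar\psi\|_{L^1}$, and its jumps at interactions add up to $O(\epsilon X)$.

Between interactions, we add to $\dot\Phi$ the sum of the jumps in $x$ of $m(W_2|y_2|-W_1|y_1|)$, which is zero. A 1-front then contributes $\mathcal F^+-\mathcal F^-$, where
\[
\mathcal F=\varsigma W_1|\beta_1|+W_2|\beta_2|,\qquad\varsigma=\sgn(-m-s).
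\]
Since $m$ is decreasing, $\varsigma^-=\sgn(v'-v_R)$ and $\varsigma^+=\sgn(v'-v_L)$. The second family is symmetric.

\step1 \emph{Small fronts.} We claim that a small front contributes at most $C\sigma\zeta_+-c\zeta_-$. Inside a strip this is clear, since $\zeta\ge c$ and the contribution is $O(\sigma)$.

Outside the strips $W_1=W_2$, and we normalize $W^-=1$, $W^+=e^{-k\sigma}$. For a 1-front, $|m+s|/(m-s)$ is bounded by a constant less than $1$. So \eqref{zeta} gives
\[
\mathcal F^-\ge|\beta_2^-|-|\beta_1^-|\ge c|B|-C|\zeta|.
\]
Also $|\beta_i^+-\beta_i^-|\le C\sigma|B|$. For $k$ large, and then $\epsilon$ small, it follows that
\[
\mathcal F^+-\mathcal F^-\le-ck\sigma|B|+Ck\sigma|\zeta|+(\varsigma^+-\varsigma^-)W^+|\beta_1^+| .
\]
There are three cases.
\begin{itemize}
\item If $v'$ is not strictly between $v_L$ and $v_R$, then $\zeta\ge0$ and we can take $\varsigma^+=\varsigma^-$. (When one of these signs vanishes, so does the corresponding $\beta_1$.)
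\item If $v'$ is between them and the front is a shock, then $\varsigma^+-\varsigma^-=-2$. Since $|m^++s|\le C\sigma$, \eqref{zeta} gives $|\zeta|\le C(|\beta_1^+|+\sigma|B|)$. So the contribution is at most $-c|\zeta|$.
\item If $v'$ is between them and the front is a rarefaction front, then $|\zeta|\le C\sigma^2$ and $|\beta_1^+|\le C\sigma|y_1^+|\le C\sigma(|B|+\sigma)$. The last term is absorbed for large $k$.
\end{itemize}
This proves the claim.

\step2 \emph{Strong shocks.} We claim that a strong shock contributes at most $-c|B|$. Consider a strip of the first family, and recall Lemma \ref{glimm}(ii).

At its left end, $b'$ is close to $b_L$, so $\varsigma^-=1$. The contribution is at most $CA|B|-cA^2|B|$.

At its right end, $b'$ is close to $b_R$, so $\varsigma^+=-1$. Up to a positive factor, the contribution is at most
\[
|\beta_2^+|-|\beta_1^+|+A^{-1}|\beta_1^-|-A|\beta_2^-| .
\]
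From the definition of the $\beta_i$,
\[
(m^++m^-)\beta_2^+=2m^+\beta_2^--(m^+-m^-)\beta_1^+ .
\]
So $|\beta_2^+|\le(1-c)|\beta_1^+|+2|\beta_2^-|$. Since $|B|\le C(|\beta_1^+|+|\beta_2^-|)$, the claim holds for large $A$.

As $\Phi(0)=0$, Steps 1 and 2 give
\begin{equation}\label{est1}
X+\mathcal D\le C(Z_w+Z_f+\epsilon X+\mathcal R).
\end{equation}

\step3 \emph{The term $Z_w$.} Let
\[
\mathcal Y=\sum_{\rm weak}\sigma_\alpha\int_{-\infty}^{x_\alpha}(\delta u-s_\alpha\delta v)\,dx,
\]
each difference being taken in the order attached to $\alpha$. Up to the Rankine--Hugoniot errors of the fronts, the time derivative of $\int_{-\infty}^{x_\alpha}(\delta v,\delta u)\,dx$ is $-B$. So $\dot{\mathcal Y}=-\sum_{\rm weak}\sigma\zeta$, up to the omitted terms. By Lemma \ref{glimm}(i) and (iii), $|\mathcal Y|\le C\epsilon X$, and the jumps of $\mathcal Y$ add up to $O(\epsilon X)$. Hence
\begin{equation}\label{est2}
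Z_w\le C(\epsilon X+\epsilon\mathcal D+\mathcal R).
\end{equation}

\step4 \emph{The term $Z_f$.} Fans occur only in case (O), and then there is at most one strip. We integrate the nonnegative density
\[
\delta u^2+m^2\delta v^2=(\nabla\eta(\psi)-\nabla\eta(\bar\psi))\cdot(\psi-\bar\psi)
\]
over the half-line behind the strip, or over $\R$ if there is no strip. This set contains all fan fronts. With the flux $(\nabla\eta(\psi)-\nabla\eta(\bar\psi))\cdot(f(\psi)-f(\bar\psi))$, an interior front contributes
\[
-[\nabla\eta(b)]\cdot B=[p]B_v-[u]B_u=-[u]\,\zeta
\]
to the time derivative. Here we used $[p]=s[u]$, which holds up to $O(\sigma^3)$ at rarefaction fronts. At a fan front $[u]=\sigma/2$. At the end of the half-line the two solutions differ by $O(\epsilon)$, so the boundary term is $O(\epsilon|B|)$. The integral vanishes at $t=0$. Hence
\begin{equation}\label{est3}
Z_f\le C(Z_w+\epsilon\mathcal D+\mathcal R).
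\end{equation}

The constants in \eqref{est1}--\eqref{est3} do not depend on $\epsilon$. For small $\epsilon$ the three estimates give $X\le C\mathcal R$. \qed

\section{Proofs of the main theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{main}}
Let $\epsilon$ be as in Lemma \ref{glimm} and Proposition \ref{second}. It does not depend on $\K$. Choose step functions $\psi^0_\nu$ converging to $\bar U^0$ in $L^\infty$, with $\|\psi_\nu^0-R^0\|_{BV}\le\epsilon$. Let $\bar\psi_\nu$ be unshifted tracking solutions with these data.

By Lemma \ref{glimm} and Helly's theorem, a subsequence of the $\bar\psi_\nu$ converges in $L^1_{\rm loc}$, locally uniformly in $t$, to a function $\bar U$. This function has uniformly bounded variation in $x$, and is Lipschitz in $t$ with values in $L^1_{\rm loc}$. The shocks of $\bar\psi_\nu$ satisfy \eqref{entropy} on any box containing $\B$. The rarefaction fronts produce errors $O(\nu)$ per unit time. So $\bar U$ is an entropy solution.

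Now let $U\in\Sol_\K(T)$. We may enlarge $\K$ so that it contains $\B$ in its interior. Let $\psi_\nu$ be given by Proposition \ref{first}. By Propositions \ref{first} and \ref{second},
\begin{align*}
\|U(T)-\bar\psi_\nu(T)\|_{L^1(x_1,x_2)}&\le\|U(T)-\psi_\nu(T)\|_{L^1(x_1,x_2)}+C\,\mathcal C(T)+C\nu(1+T)\\
&\le L\|U^0-\psi^0_\nu\|_{L^1(x_1-rT,x_2+rT)}+C\nu(1+T).
\end{align*}
Letting $\nu\to0$ gives \eqref{kruzhkov}. \qed

\subsection{Proof of Theorem \ref{large}(a)}
Each $x_0\in[-\infty,\infty]$ has a neighborhood $O$ such that $\bar U^0|_O$, extended by constants, satisfies the hypothesis of Theorem \ref{main} for the Riemann datum $\bar U^0(x_0\pm)$ placed at $x_0$. For $x_0=\pm\infty$ this datum is a constant. Finitely many such intervals $O_j$ cover $\R$. Let $\bar U_j$ be the corresponding solutions.

By Theorem \ref{main}, $\bar U_j$ and $\bar U_k$ agree on the triangle with base $O_j\cap O_k$ and a fixed slope. So for a short time they patch together to an entropy solution $\bar U$. Given $\K$, let $r$ be at least as large as all the speeds provided by Theorem \ref{main}. Take $T_0$ so small that the triangles of slope $r$ over the $O_j$ cover $\R\times[0,T_0]$. Adding the finitely many estimates gives \eqref{kruzhkov}. \qed

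\subsection{Proof of Theorem \ref{large}(b)}
Enlarge $\K$ so that $\bar U\in\Sol_\K(T)$. Call a time $t_0$ \emph{good} if the assertion holds on $[0,t_0]$ for every bounded interval. By (a), applied to $U$ and to $\bar U$ from time $t_0$, a good time $t_0<T$ is followed by an interval of good times. It remains to show that $t_0$ is good if all earlier times are. By compactness it suffices to estimate $U-\bar U$ near one point $x_0$, on some interval $[t_1,t_0]$, in terms of its values at time $t_1<t_0$.

Let $\xi_j$, $b_j$ and $R_t$ be as in Definition \ref{piecewise}. By the Lax inequalities, adjacent shocks have different speeds. So $\xi_{j+1}(t)-\xi_j(t)\ge c(t_0-t)$ for $t$ near $t_0$. Let $\epsilon$ and $r$ be valid for the patterns $R_t$ and for the constant patterns $b_0$ and $b_n$. Choose $\rho$ and then $t_1$ such that, with $O=(x_0-\rho,x_0+\rho)$,
\[
\|\bar U(t)-R_t\|_{BV(O)}\le\epsilon\quad\text{for }t_1\le t<t_0,\qquad r(t_0-t_1)\le\rho/8 .
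\]
Let $d>\|U(t_1)-\bar U(t_1)\|_{L^1(O)}$.

Extend $\bar U(t_1)|_O$ by constants and approximate it by step functions. From these data start three tracking solutions at time $t_1$: an unshifted one $\bar\psi$, and those given by Proposition \ref{first} for $U$ and for $\bar U$, called $\psi$ and $\tilde\psi$. Consider the times up to which the strips of $(\psi,\bar\psi)$ are disjoint, and likewise those of $(\tilde\psi,\bar\psi)$. At such times, Propositions \ref{first} and \ref{second} give, as $\nu\to0$,
\[
\|\psi-\bar\psi\|_{L^1(\R)}+\|U-\bar\psi\|_{L^1(O_1)}\le Cd+o(1),\qquad
\|\tilde\psi-\bar\psi\|_{L^1(\R)}+\|\bar U-\bar\psi\|_{L^1(O_1)}=o(1),
\]
where $O_1=\{|x-x_0|\le3\rho/4\}$.

Each of $\psi$, $\tilde\psi$, $\bar\psi$ and $\bar U|_O$ is within $C\epsilon$ of a step function with values $b_0,\dots,b_n$, whose $u$-components strictly decrease. So the $L^1$ distances control the distances between corresponding strong shocks. The $j$-th strong shocks of the three tracking solutions are therefore within $Cd+o(1)$ of $\xi_j(t)$. By a continuity argument, for small $\nu$ the strips remain disjoint up to time $t_2=t_0-C_1d$, with $C_1$ independent of $U$.

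If $t_2\le t_1$, then $d$ is bounded below and the estimate is trivial. Otherwise, letting $\nu\to0$,
\[
\|U(t)-\bar U(t)\|_{L^1(O_1)}\le Cd\qquad\text{for }t_1\le t\le t_2 .
\]
At time $t_2$ all the $\xi_j$ are within $Cd$ of $x_0$. To their left and right, $\bar U(t_2)|_O$ is within $\epsilon$ of $b_0$ and $b_n$ in $BV$. Apply Theorem \ref{main} to $U$ and $\bar U$ on each side, starting at time $t_2$. For $t\in[t_2,t_0]$ this bounds the $L^1$ distance on $\{Cd\le|x-x_0|\le\rho/2\}$ by $Cd$. The remaining interval has length $O(d)$, and both solutions are bounded. This completes the proof. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{glimm}}
The argument follows \cite{Gli,Chern,Sch}. We check that it uses only the signs of the speeds. We argue by induction on the interactions, assuming (i) and (ii) so far. In particular, small fronts have strength $O(\epsilon)$.

\step1 \emph{Local estimates.} Suppose that two small fronts meet. In Riemann coordinates, the signed outgoing strength in each family is the sum of the incoming ones, up to
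\begin{equation}\label{cubic}
O\big(\sigma\sigma'(\sigma+\sigma')\big)=O(\epsilon\sigma\sigma').
\end{equation}
This is the classical estimate for $2\times2$ systems \cite{Gli,BC1}.

Suppose that a weak front of strength $\sigma$ meets a strong shock. The shock changes by $O(\sigma)$, and one wave of the other family, of strength $O(\sigma)$, leaves behind it. A front arriving from behind belongs to the family of the shock. In that case \eqref{slope} shows that the outgoing wave has strength $(\varrho+O(\epsilon))\sigma$. Here $\varrho<1$ is the ratio of the second derivative in \eqref{slope} to the first.

These estimates give (iii).

\step2 \emph{The Glimm functional.} Let $\omega\ge1$ be constant between strong shocks, and larger by a big factor $A_1$ ahead of each strong shock than behind it. Put $V=\sum_{\rm weak}\omega(x_\alpha)\sigma_\alpha$. Let $\mathcal Q$ be the sum of $\sigma\sigma'$ over the approaching pairs of small fronts. A pair is approaching if it consists of a 2-front to the left of a 1-front, or of two fronts of one family that are not both rarefaction fronts.

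Only approaching pairs can meet, because adjacent rarefaction fronts of one family diverge. Two fan fronts are never approaching, and a fan front never meets a strong shock. In particular $V+\mathcal Q\le C\epsilon$ initially.

At an interaction with a strong shock, $\Delta V\le-cI$ and $\Delta\mathcal Q\le CMI$. At an interaction of small fronts, \eqref{cubic} gives $\Delta\mathcal Q\le-\sigma\sigma'/2$ and $\Delta V\le C\epsilon\sigma\sigma'$. If a shock meets a rarefaction front of its own family, $V$ decreases in addition by $\min(\sigma,\sigma')$. Choose $k_1>0$ small, and then $\epsilon$ small. Then
\[
\Delta(V+k_1\mathcal Q)\le-cI
\]
at every interaction. So $V+\sum I\le C\epsilon$. The strength of each strong shock and the total strength of each fan change by at most $C\sum I$. This gives the bound $M$ and, by summing the jumps from the left, assertion (ii).

\step3 \emph{Rarefaction fronts.} Follow a rarefaction front, say of the first family, from its creation or its last cutting. Its strength can grow only when it crosses a small 2-front, of strength $\sigma'$, and then by a factor at most $1+C\epsilon\sigma'$. The total strength of the small 2-fronts to its left drops by $\sigma'$ at such a crossing. At other interactions that total grows by at most $CI$. So the crossed strengths add up to at most $M+C\epsilon$, and the strength of the front stays below $2\nu$.

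\step4 \emph{The number of interactions.} Cutting a wave into several fronts requires $I\ge c\nu$, so it happens finitely often. Suppose that interaction times accumulate at a time $t_*$. Then shortly before $t_*$ the number of fronts is constant. Each interaction then emits a 1-front on the left and a 2-front on the right.

Number the fronts from left to right. Take a maximal block $i,\dots,j$, with $i<j$, in which every adjacent pair interacts infinitely often. Then $x_j-x_i\to0$ as $t\uparrow t_*$. But eventually front $i$ interacts only on its right, so it is always a 1-front. Likewise front $j$ is eventually always a 2-front. Hence $x_j-x_i$ is eventually strictly increasing, a contradiction. \qed

\begin{thebibliography}{99}
\bibitem{AMT} F. Ancona, E. Marconi and L. Talamini, Liouville type theorem and kinetic formulation for $2\times2$ systems of conservation laws, arXiv:2502.12840.
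\bibitem{BC1} A. Bressan and R. M. Colombo, The semigroup generated by $2\times2$ conservation laws, \emph{Arch. Rational Mech. Anal.} 133 (1995).
\bibitem{BC2} A. Bressan and R. M. Colombo, Unique solutions of $2\times2$ conservation laws with large data, \emph{Indiana Univ. Math. J.} 44 (1995).
\bibitem{BCP} A. Bressan, G. Crasta and B. Piccoli, Well-posedness of the Cauchy problem for $n\times n$ systems of conservation laws, \emph{Mem. Amer. Math. Soc.} 146 (2000).
\bibitem{BLY} A. Bressan, T.-P. Liu and T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 149 (1999).
\bibitem{CFK} G. Chen, C. Faile and S. G. Krupa, Solutions to conservation laws are H\"older-stable in $L^2$ in the weak-BV setting, arXiv:2507.23645.
\bibitem{CKV} G. Chen, S. G. Krupa and A. F. Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 246 (2022).
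\bibitem{Che} J. Cheng, Uniqueness \& weak-BV stability in the large for isothermal gas dynamics, arXiv:2501.16244.
\bibitem{ChFK} J. Cheng, C. Faile and S. G. Krupa, The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d convex integration, arXiv:2601.01349.
\bibitem{Chern} I-L. Chern, Stability theorem and truncation error analysis for the Glimm scheme and for a front tracking method for flows with strong discontinuities, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{Daf} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.
\bibitem{Gli} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965).
\bibitem{HL} J. Hu and P. G. LeFloch, $L^1$ continuous dependence property for systems of conservation laws, \emph{Arch. Ration. Mech. Anal.} 151 (2000).
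\bibitem{KMOV} M.-J. Kang, J. Meng, H. Oh and A. F. Vasseur, Weak-BV stability of inflow and outflow problems for the isentropic Euler system, arXiv:2610.03236.
\bibitem{KV} M.-J. Kang and A. F. Vasseur, Criteria on contractions for entropic discontinuities of systems of conservation laws, \emph{Arch. Ration. Mech. Anal.} 222 (2016).
\bibitem{Kr} S. G. Krupa, Criteria for the a-contraction and stability for the piecewise-smooth solutions to hyperbolic balance laws, arXiv:1904.09475.
\bibitem{Kr2} S. G. Krupa, The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture, arXiv:2609.09353.
\bibitem{Kru} S. N. Kruzhkov, First order quasilinear equations in several independent variables, \emph{Mat. Sb.} 81 (1970).
\bibitem{LeF} P. G. LeFloch, Haar method, averaged matrix, wave cancellations, and $L^1$ stability for hyperbolic systems, arXiv:0812.2685.
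\bibitem{LV} N. Leger and A. Vasseur, Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations, \emph{Arch. Ration. Mech. Anal.} 201 (2011).
\bibitem{Lew} M. Lewicka, Well-posedness for hyperbolic systems of conservation laws with large BV data, \emph{Arch. Ration. Mech. Anal.} 173 (2004).
\bibitem{LY} T.-P. Liu and T. Yang, A new entropy functional for a scalar conservation law, \emph{Comm. Pure Appl. Math.} 52 (1999).
\bibitem{Orb} \emph{Orbital stability and the vanishing viscosity limit for barotropic Navier--Stokes shocks of arbitrary strength}, preprint, arXiv:2612.44982.
\bibitem{PT} B. Perthame and A. E. Tzavaras, Kinetic formulation for systems of two conservation laws and elastodynamics, \emph{Arch. Ration. Mech. Anal.} 155 (2000).
\bibitem{Sch} S. Schochet, Sufficient conditions for local existence via Glimm's scheme for large BV data, \emph{J. Differential Equations} 89 (1991).
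\bibitem{Ser} D. Serre, \emph{Systems of Conservation Laws 2}, Cambridge University Press, 2000.
\bibitem{Tal1} L. Talamini, Strong time regularity and decay of $L^\infty$ solutions to $2\times2$ systems of conservation laws, arXiv:2507.18427.
\bibitem{Tal2} L. Talamini, Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems, arXiv:2606.23497.
\end{thebibliography}
\end{document}
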